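# Carathéodory's extension theorem in non-smooth convex domains of $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every biholomorphism between bounded convex domains in $\mathbb C^2$ extends to a homeomorphism of the closures. The boundaries may be non-smooth, of infinite type, and contain analytic disks. It follows that target sets, and the validity of the Wolff-Denjoy theorem, are biholomorphic invariants of such domains.

## 0. Introduction

The Wolff-Denjoy theorem is stated in the unit disk $\Delta$, but it holds in every bounded convex domain of $\mathbb C$. The reason is another classical result:

**Theorem 0.1:** (Carathéodory) *Every biholomorphism between two Jordan domains in $\mathbb C$ extends to a homeomorphism of the closures.*

In several variables the two theorems have been generalized side by side, often with the same tools. Budzyńska [Bu] proved the Wolff-Denjoy theorem in strictly convex domains with no smoothness assumption. Abate and Raissy [AR] simplified her proof and, in an arbitrary bounded convex domain, gave a subset of the boundary containing the *target set* $T(f)$ of a fixed point free self-map, that is, the union of the images of the limits of its iterates. Whether such statements describe the complex manifold, or only one of its convex realizations, depends on the boundary behavior of biholomorphisms.

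The two issues addressed in [AR], lack of smoothness and weak convexity, are the obstacles here too. Biholomorphisms between bounded convex domains are known to extend when the boundaries are $C^\infty$ ([BoS], [BL]), $m$-convex [M], or $C^{1,\alpha}$ and $\mathbb C$-strictly convex [Z2]. They also extend when one domain is a polydisk [S], a ball [BG], or Gromov hyperbolic for the Kobayashi distance [BGZ]. Further results come from visibility [BNT], which has just been established for non-smooth strictly convex and $\mathbb C$-strictly convex domains ([NS], [V]).

As far as we know, every available result needs smoothness, symmetry, or a form of negative curvature. Some hypothesis is unavoidable for the metric methods. In the bidisk neither complex geodesics nor quasi-isometries need extend ([Bh], [BGZ]), and the Wolff-Denjoy theorem can fail even when there are no analytic disks in the boundary [BO]. We shall show that, for biholomorphisms in dimension two, no hypothesis is needed:

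**Theorem 0.2:** *Every biholomorphism $F\colon\Omega\to D$ between bounded convex domains in $\mathbb C^2$ extends to a homeomorphism $\overline\Omega\to\overline D$.*

Section 1 collects preliminary facts; as in [AR], the basic tool is that homotheties are holomorphic self-maps of a convex domain. In Section 2 we shall prove that $F$ almost preserves straight lines wherever $\Omega$ is close to a product, with a *linear* bound on the error. This is a local, quantitative relative of Suffridge's theorem [S] on convex maps of the polydisk. In Section 3 we shall compare the sizes of the largest affine disks in $\Omega$ and in $D$, and deduce that $F$ is continuous at every boundary point that is not the center of a disk in the boundary. Section 4 deals with the remaining points. Finally, Section 5 contains the consequences for iteration theory.

## 1. Preliminaries

*1.1. Intrinsic geometry*

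Let $X\subset\mathbb C^2$ be a convex domain containing no complex lines. We denote by $k_X$ and $\kappa_X$ its Kobayashi distance and metric, with $\kappa_\Delta(0;1)=1$, and by $\delta_X$ the Euclidean distance from $\partial X$. Subscripts are dropped when clear, and $\mathbb B$ is the Euclidean unit ball. By Lempert's theorem ([L], [A]; see [BrS] for unbounded domains), for all $z\in X$ and $v\ne0$ there is a *geodesic pair*: holomorphic maps $\varphi\colon\Delta\to X$ and $\rho\colon X\to\Delta$ with $\rho\circ\varphi=\mathrm{id}$, $\varphi(0)=z$ and $\varphi'(0)=v/\kappa(z;v)$.

**Definition 1.1:** The *indicatrix* at $z$ is $I(z)=\{v\mid\kappa(z;v)\le1\}$. We put
$$r(z)=\max\{|v|\mid v\in I(z)\},\qquad m(z)=\log\frac1{r(z)}.$$

**Lemma 1.2:** *Let $z,w\in X$ and $d=k(z,w)$. Then:*

(i) *$I((1-s)z+sw)\supseteq(1-s)I(z)+sI(w)$ for $s\in[0,1]$; so $\kappa(z;\cdot)$ is a norm and $1/\kappa(\cdot\,;v)$ is concave;*

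(ii) *$z+\Delta v\subset X$ implies $v\in I(z)$, which implies $z+\frac12\Delta v\subset X$;*

(iii) *$\kappa(z;w-z)\le e^{2d}-1$, $\ I(w)\subseteq e^{2d}I(z)$, and $\delta(w)\le e^{2d}\delta(z)$.*

*Proof:* For (i), take convex combinations of disks. Next, $X$ is an intersection of half-spaces $\{\operatorname{Re}\sigma>0\}$ with $\sigma$ complex affine. Schwarz's lemma gives $|d\sigma(v)|\le2\operatorname{Re}\sigma(z)$ for $v\in I(z)$, and $|\sigma(w)-\sigma(z)|\le(e^{2d}-1)\operatorname{Re}\sigma(z)$. This proves (ii) and the first inequality in (iii). It also shows that $z=(1-e^{-2d})z^*+e^{-2d}w$ with $z^*\in\overline X$, and the homothety of center $z^*$ sending $w$ to $z$ gives the rest. □

We shall use Frankel's compactness theorem ([F]; see also [Z1]):

**Theorem 1.3:** *Let $X_\nu\ni0$ be convex domains whose indicatrices at $0$ contain a fixed ball and lie in a fixed ball. Then a subsequence converges, in the local Hausdorff topology, to a convex domain without complex lines, and the Kobayashi distances and metrics converge locally uniformly. Biholomorphisms fixing $0$ between two such sequences subconverge to a biholomorphism between the limits.*

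From now on $F\colon\Omega\to D$ is as in Theorem 0.2, and $G=F^{-1}$. We can assume that both domains contain $0$ and lie in $\frac18\mathbb B$, so that $m\ge1$, and that $F(0)=0$. The constants $c,C>0$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, depend only on $\Omega$ and $D$ unless otherwise indicated.

Let $X$ be $\Omega$ or $D$. The indicatrix $I(z)$ lies in a ball of radius $r(z)$ and in a slab $\{|\langle v,n\rangle|\le2\delta(z)\}$ with $|n|=1$. Hence
$$|\det(u,v)|\lesssim\delta(z)\,r(z)\qquad\text{for }u,v\in I(z).\tag{1.1}$$
Projecting orthogonally onto $\mathbb Cu$, we deduce that
$$u\in MI(z),\quad|u|\ge r(z)/M\quad\Longrightarrow\quad I(z)\subseteq C_M\bigl(\Delta u+\delta(z)\mathbb B\bigr).\tag{1.2}$$

**Lemma 1.4:** *Let $z,w\in X$. Then:*

(i) *$k(z,(1-t)z)\lesssim\log(1+t/\delta(z))$ for $t\in[0,1]$;*

(ii) *if $\kappa(w;z-w)\le M$, then $k(0,w)\le k(0,z)+C\log(2+M)$;*

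(iii) *if $w-z\in MI(z)$, and some $u\in MI(z)\cap MI(w)$ has $|u|\ge r(z)/M$, then $k\bigl(z,(1-\delta(z))w\bigr)\le C_M$.*

*Proof:* (i) By concavity $\delta((1-s)z)\gtrsim\delta(z)+s$; integrate along the segment.

(ii) By Lemma 1.2(ii), $w=(1-s)y+sz$ with $y\in X$ and $s=1/(2M+3)$. The homothety of center $y$ and ratio $s$ sends $z$ to $w$, and sends $0$ to a point with $\delta\gtrsim s$. Now apply (i).

(iii) Put $K=\Delta u+\delta(z)\mathbb B$. By Lemma 1.2(i), the indicatrix contains $c_MK$ at both points, and hence along the segment joining them. By (1.2) their difference lies in $C_MK$. □

*1.2. Radii*

Given $p\in\partial\Omega$, the *radius* ending at $p$ is $x(\tau)=(1-e^{-\tau})p$, for $\tau\ge0$. Put $U=\Omega\cap\mathbb Cp$. Using a supporting half-space at $p$ for the lower bounds on $\kappa$ and $k$, we get $\delta(x(\tau))\approx e^{-\tau}$, $\ \kappa(x(\tau);e^{-\tau}p)\approx1$, and
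$$\tfrac12(\tau'-\tau)\le k_\Omega(x(\tau),x(\tau'))\le k_U(x(\tau),x(\tau'))\lesssim\tau'-\tau\qquad(\tau\le\tau').\tag{1.3}$$
So the radius is a quasi-geodesic of the hyperbolic plane $U$, and the Morse lemma [BH, III.H.1.7] gives
$$k_U(0,x(\tau))+k_U(x(\tau),x(\tau'))\le k_U(0,x(\tau'))+C.\tag{1.4}$$

**Lemma 1.5:** *Fix $\Theta\ge0$ and put $m=m(x(\Theta))$. Then:*

(i) *$k_\Omega(0,x(\tau))+k_U(x(\tau),x(\tau'))\le k_\Omega(0,x(\tau'))+Cm$ for $\tau\le\tau'\le\Theta$;*

(ii) *if $L$ is large enough, there are at most $Cm$ disjoint intervals of length $L$ in $[0,\Theta]$ on which $k_\Omega(0,x(\cdot))$ increases by less than $L/4$.*

*Proof:* Write $x=x(\Theta)$. We claim that
$$k_U(0,x)\le k_\Omega(0,x)+Cm.\tag{1.5}$$
If $r(x)\le Me^{-\Theta}$, with $M$ a large constant, this follows from (1.3). Otherwise take a unit vector $h$ with $r(x)h\in I(x)$. A supporting functional at $p$ is $O(1/M)$ on $h$, so $h$ is uniformly transverse to $p$. Let $\pi$ be the projection onto $\mathbb Cp$ along $h$, and $\varepsilon=c\,r(x)$. For $y\in\Omega$ we have
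$$x+\varepsilon(\pi(y)-x)=(1-\varepsilon)(x+\beta h)+\varepsilon y\qquad\text{with }|\beta|\lesssim\varepsilon,$$
and this point lies in $U$ if $c$ is small. We have defined a holomorphic map $\Omega\to U$ fixing $x$ and sending $0$ to $(1-\varepsilon)x$. Since $k_U(0,(1-\varepsilon)x)\lesssim m$, the claim follows.

By (1.4), on any interval the increment of $k_U(0,x(\cdot))-k_\Omega(0,x(\cdot))$ is at least $-C$. So this function is at most $Cm$ on $[0,\Theta]$, and (1.4) gives (i). On an interval as in (ii) the increment is at least $L/4-C$. If there are $N$ such intervals, (1.5) yields $NL/4-C(2N+1)\le Cm$. □

*1.3. Flat points*

**Definition 1.6:** A point $p\in\partial\Omega$ is *flat* if it is the center of a non-trivial affine disk contained in $\overline\Omega$.

If $x_\nu\to p\in\partial\Omega$ and $m(x_\nu)$ is bounded, then $p$ is flat. Conversely, $m$ is bounded on the radius ending at a flat point. Such a disk lies in every complex supporting line at $p$, so this line is unique. We write it as $\{\sigma=0\}$, with $\sigma$ affine and $\operatorname{Re}\sigma>0$ on $\Omega$. The set $\Sigma=\mathbb R_{>0}\,\sigma(\Omega)$ is an open sector.

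**Lemma 1.7:** *Let $p$ be flat.*

(i) *If $\Sigma'\subset\Sigma$ is a strictly smaller sector, with sides in $\Sigma$, then every $y$ close enough to $p$ with $\sigma(y)\in\Sigma'$ belongs to $\Omega$.*

(ii) *Assume that $F$ has a limit $F^*(p)$ along the radius ending at $p$. If $y_\nu\to p$ in $\Omega$ and $|\sigma(y_\nu)|\lesssim\max_{I(y_\nu)}|d\sigma|$, then $F(y_\nu)\to F^*(p)$.*

*Proof:* (i) Write $\sigma(y)=s\,\sigma(y_0)$, with $y_0$ in a fixed compact subset of $\Omega$ and $s>0$ small. Then $y=(1-s)a+sy_0$, where $a\in\{\sigma=0\}$ is close to $p$ and hence lies in $\overline\Omega$.

(ii) By Lemma 1.2(ii) the values $\sigma(y_\nu)$ stay in some $\Sigma'$. Let $y'_\nu\in\mathbb Cp$ satisfy $\sigma(y_\nu')=\sigma(y_\nu)$. By (i), $\Omega$ contains a disk of fixed radius centered at $y'_\nu$ and parallel to $\{\sigma=0\}$, so $F(y_\nu)-F(y'_\nu)\to0$. Finally, $F(y'_\nu)\to F^*(p)$ by Lindelöf's theorem. □

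## 2. Straight lines

The convexity of the target enters through the following averaging lemma.

**Lemma 2.1:** *Let $\Psi\colon\Delta^2\to D$ be holomorphic in $(\zeta,\lambda)$, and put $z=\Psi(0,0)$ and $b=\partial_\lambda\Psi(0,0)$. Let $\xi$ be a linear form with $|\xi|\le1$ on $I(z)$ and $\xi(b)\ge1-\eta$. Then for $|\zeta|\le1/2$ we have*
$$|\xi(\partial_\zeta\Psi(\zeta,0))|\lesssim\eta,\qquad|\xi(\partial_\lambda\Psi(\zeta,0))-\xi(b)|\lesssim\sqrt\eta.$$

*Proof:* Write $\Psi(\zeta,0)=z+\sum_{j\ge1}a_j\zeta^j$. For $|\omega|=1$, the map
$$\lambda\mapsto\frac1j\sum_{\zeta^j=\omega\lambda}\Psi(\zeta,\lambda)$$
is a holomorphic disk in $D$ centered at $z$, with derivative $b+\omega a_j$ at $0$. Hence $|\xi(a_j)|\le\eta$, which gives the first estimate.

Now put $B(\zeta)=\xi(\partial_\lambda\Psi(\zeta,0))$. Averaging the disks $\Psi(\zeta,\omega(\zeta)\,\cdot)$ over the circle $|\zeta|=3/4$, with $|\omega|=1$ and $\omega B=|B|$, we see that the mean of $|B|$ is at most $1$. The mean of $\operatorname{Re}B$ is at least $1-\eta$. Since $(\operatorname{Im}B)^2\le2|B|(|B|-\operatorname{Re}B)$, the mean of $|\operatorname{Im}B|$ is at most $\sqrt{2\eta}$. Schwarz's integral formula concludes. □

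Fix a radius $x(\tau)$ ending at $p$ and a time $\Theta$. Put $z(\tau)=F(x(\tau))$ and $m=m(x(\Theta))$, and choose a unit vector $h$ with $r(x(\Theta))h\in I(x(\Theta))$. By Lemma 1.2(i) the function
$$\ell(\tau)=\log\bigl[(1-e^{-\tau})\,\kappa(x(\tau);h)\bigr]$$
is non-decreasing, and $\ell(\Theta)-\ell(1)\lesssim m$. Where $\ell$ is almost constant, $\Omega$ is almost a product:

**Proposition 2.2:** *There is $c_1\in(0,1/4)$ with the following property. Let $\tau\ge1$ and assume that $\eta=\ell(\tau+1)-\ell(\tau)$ is small enough. Put $x=x(\tau)$, $v=e^{-\tau}p$ and $u=h/\kappa(x;h)$. Then:*

(i) *$\kappa(x;\alpha v+\beta u)\approx|\alpha|+|\beta|$ for all $\alpha,\beta\in\mathbb C$.*

*Moreover, for complex $\alpha,\beta,s$ of modulus at most $c_1$:*

(ii) *$\log\kappa(x+\alpha v+\beta u;\,sv+u)=g(\beta)+O(\eta)$, where $g$ has bounded $C^3$ norm;*

(iii) *$dF_{y+\alpha v}(v)\in\mathbb C\,dF_y(v)+C\eta\,I(F(y))$, where $y=x+\beta u$;*

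(iv) *$dF_{x+\alpha v}(u)\in dF_x(u)+\mathbb C\,dF_x(v)+C\sqrt\eta\,I(F(x))$.*

*Proof:* Let $\varphi$ be a complex geodesic through $x(\tau+1)$ in the direction $h$. Define $t\approx e^{-\tau}$ by $x=(1-t)x(\tau+1)$, and put
$$\Phi(\zeta,\lambda)=(1-t)\varphi(\lambda)+t\,c\,\zeta p .$$
For $c$ small, $\Phi$ maps $\Delta^2$ into $\Omega$. We have $\Phi(0,0)=x$ and $\partial_\lambda\Phi(\zeta,0)=e^{-\eta}u$.

Take $\rho\colon\Omega\to\Delta$ with $\rho(x)=0$ and $d\rho_x(u)=1$, and put $\omega=\rho\circ\Phi$. The function $1-\partial_\lambda\omega(\zeta,0)$ has non-negative real part, so on compact sets it is $O(\eta)$ by Harnack's inequality. The Schwarz-Pick inequality of the bidisk,
$$(1-|\zeta|^2)|\partial_\zeta\omega|+(1-|\lambda|^2)|\partial_\lambda\omega|\le1-|\omega|^2,$$
then gives $\omega(\zeta,0)=O(\eta)$. The same Harnack argument applied to $(\omega-\omega_0)/(\lambda(1-\bar\omega_0\omega))$, with $\omega_0=\omega(\zeta,0)$, gives $\omega=\lambda+O(\eta)$ on compact subsets of $\Delta^2$.

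In particular $d\rho_x(v)=O(\eta)$. Since $\kappa(x;v)\approx1$, this proves (i). Bounding $\kappa$ from above with $\Phi$ and from below with $\rho$, we also get
$$\kappa\bigl(\Phi;\,\partial_\lambda\Phi+s'\partial_\zeta\Phi\bigr)=\frac{1+O(\eta)}{1-|\lambda|^2}\qquad\text{for }|\zeta|,|\lambda|,|s'|\le\tfrac12.\tag{2.1}$$

In the coordinates $(\alpha,\beta)$ we have $\Phi=(c'\zeta+\varphi_1(\lambda),\varphi_2(\lambda))$, with $c'\approx1$, $\varphi_1'(0)=0$ and $\varphi_2'(0)=e^{-\eta}$. By (i) and Lemma 1.2(iii), the $\varphi_j$ are uniformly bounded on compact sets. So $\Phi$ maps a small bidisk biholomorphically onto a neighborhood of $x$ of definite size in these coordinates. Now (2.1) gives (ii), with $g(\varphi_2(\lambda))=-\log\bigl(|\varphi_2'(\lambda)|(1-|\lambda|^2)\bigr)$.

Finally, recenter $\Phi$ at $y$, by an affine map in $\zeta$ and a Möbius map in $\lambda$, and compose with $F$. By (2.1) and the Hahn-Banach theorem, Lemma 2.1 applies with $C\eta$ in place of $\eta$. It gives a form $\xi$ of norm one at $F(y)$ which is $O(\eta)$ on all the vectors $dF_{y+\alpha v}(v)$. These vectors have norm $\approx1$ and $\ker\xi$ is a line, so (iii) follows. For $y=x$, the second estimate of the lemma gives (iv). □

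We shall now choose a large constant $L$, and afterwards a small constant $\eta_0$.

**Definition 2.3:** The *blocks* are the intervals $J_j=[jL,(j+1)L]\cap[0,\Theta]$. The block $J_j$ is *good* if $j\ge2$, $\ (j+1)L+1\le\Theta$, the number
$$\eta_j=\ell((j+1)L+1)-\ell((j-1)L)$$
is at most $\eta_0$, and $k(0,x(\tau))-k(0,x(\tau-L))\ge L/4$ for all $\tau\in J_j$. Otherwise it is *bad*, and we put $\eta_j=1$. A *window* is a union of consecutive good blocks with $\sum\eta_j\le2\eta_0$.

By the monotonicity of $\ell$ and Lemma 1.5(ii),
$$\sum_j\eta_j\lesssim m.\tag{2.2}$$
Therefore $[0,\Theta]$ splits into $O(m)$ windows and bad blocks.

**Proposition 2.4:** *Let $\|\cdot\|$ be a norm on $\mathbb C^2$, and let $\lambda\in\mathbb C$ satisfy $\kappa(x(\tau);\lambda h)\le c_1$ on the blocks under consideration. Put*
$$V_j=\sup_{\tau\in J_j}\Bigl\|\frac d{d\tau}F(x(\tau)+\lambda h)\Bigr\|,\qquad M_j=\sup\{\|w\|\mid w\in I(z(\tau)),\ \tau\in J_j\}.$$
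*Then $V_j\lesssim M_j$ and*
$$V_j\le\tfrac14V_{j-1}+C\eta_jM_j.\tag{2.3}$$

*Proof:* Put $w(\tau)=F(x(\tau)+\lambda h)$. It stays at bounded Kobayashi distance from $z(\tau)$, and its velocity $\dot w$ has Kobayashi norm $\approx1$. This gives the first assertion, and (2.3) for bad blocks.

Let $J_j$ be good and $\tau\in J_j$. Applying Proposition 2.2(iii) $O(L)$ times, we get
$$\dot w(\tau')\in\gamma(\tau')\,\dot w(\tau)+C_L\eta_j\,I(w(\tau))\qquad\text{for }\tau-L\le\tau'\le\tau,$$
with $\gamma(\tau')\in\mathbb C$. On the other hand $k(0,w(\tau))-k(0,w(\tau-L))\ge L/4-C$. By Lemma 1.4(ii), the vector $w(\tau)-w(\tau-L)$ has norm at least $e^{cL}$ at $w(\tau)$, once $L$ is large. Integrating in $\tau'$ we get
$$e^{cL}\le CL\sup|\gamma|+C_L\eta_0,$$
where $c$ and $C$ do not depend on $L$. If $L$ is large and then $\eta_0$ is small, there is $\tau'$ with $|\gamma(\tau')|\ge4$. Thus $V_j\le\frac14\max\{V_{j-1},V_j\}+C_L\eta_jM_j$, and (2.3) follows. □

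From now on $L$ is fixed. The next proof fixes $\eta_0$.

**Proposition 2.5:** *If $\tau\le\tau'$ belong to the same window, then:*

(i) *$z(\tau')-z(\tau)\in CI(z(\tau))$ and $I(z(\tau'))\subseteq CI(z(\tau))$;*

(ii) *there is $u\in I(z(\tau'))$ with $\kappa(z(\tau);u)\ge c$.*

*Proof:* On a window $\kappa(x(\cdot);h)$ varies by a bounded factor. So we can choose $\varrho>0$ with $c\le\kappa(x(\cdot);\varrho h)\le c_1$ there. Put $b(\tau')=dF_{x(\tau')}(\varrho h)$ and $\|\cdot\|=\kappa(z(\tau);\cdot)$. Let $M$ be the largest $M_j$ over the blocks of the window, from the one containing $\tau$ onwards.

Let $i\in\mathbb N$ and $\tau_i=\tau+iL\le\tau'$. Summing (2.3) we get, for $|\lambda|\le\varrho$,
$$\|F(x(\tau')+\lambda h)-F(x(\tau_i)+\lambda h)\|\lesssim4^{-i}+\eta_0M .$$
By Cauchy's estimate in $\lambda$, the same bound holds for $\|b(\tau')-b(\tau_i)\|$. Moreover (2.3) gives $\|\dot z(\tau')\|\lesssim1+\eta_0M$. By Proposition 2.2(i), $I(z(\tau'))\subseteq C(\Delta\dot z(\tau')+\Delta b(\tau'))$. Taking $i=0$ we obtain $M\lesssim1+\eta_0M$. Hence $M\lesssim1$ if $\eta_0$ is small, and (i) follows.

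For $\tau'\le\tau_i$, repeated use of Proposition 2.2(iii) and (iv) gives
$$b(\tau')\in b(\tau)+\mathbb C\,\dot z(\tau)+C_i\sqrt{\eta_0}\,I(z(\tau)).$$
By Proposition 2.2(i), $b(\tau)$ is at $\|\cdot\|$-distance at least $c$ from $\mathbb C\dot z(\tau)$. Combining the two estimates, $\|b(\tau')\|\ge c-C_i\sqrt{\eta_0}-C(4^{-i}+\eta_0)$ for every $\tau'\ge\tau$ in the window. Choosing $i$ large and then $\eta_0$ small proves (ii). □

## 3. The size of the indicatrix

The indicatrix $I(z(\tau))$ has two axes, and by Proposition 2.5 one of them keeps its size across a window. The difficulty is that this might be the *short* axis, while the long one shrinks. We shall show that this cannot last long.

**Theorem 3.1:** *We have $m_D(F(x))\lesssim m_\Omega(x)^3$ for all $x\in\Omega$. Consequently $r_D(F(x))\le\exp(-c\,m_\Omega(x)^{1/3})$.*

*Proof:* The second assertion is the first one applied to $G$. Write $x=x(\Theta)$ and keep the notation of Section 2. Put $r'(\tau)=r_D(z(\tau))$ and $\delta'(\tau)=\delta_D(z(\tau))$. By Lemma 1.2(iii), their logarithms are Lipschitz functions of $\tau$.

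*Step 1: the two parts of a window.* Let $[a,b]$ be a window, $M$ a large constant, and $a'$ the first time in it with $r'(a')\le Mr'(b)$. We call $[a,a']$ the *initial part* and $[a',b]$ the *final part*. By Proposition 2.5(i), $r'\approx r'(b)$ on the final part. We claim that
$$\delta'(a')\gtrsim\delta'(a).\tag{3.1}$$

We can assume $a'>a$, so that $r'(a')=Mr'(b)$. By Proposition 2.5(ii) there are $u\in I(z(b))$ and a form $\xi$ with $|\xi|\le1$ on $I(z(a))$ and $|\xi(u)|\ge c$. The Euclidean norm $|\xi|$ is at most $1/\delta'(a)$. Take $w\in I(z(a'))$ with $|w|=r'(a')$. Then $|\xi(w)|\le C$, so the vector $w_0=w-\xi(w)u/\xi(u)\in\ker\xi$ has length at least $r'(a')/2$ if $M$ is large. Therefore
$$|\det(u,w)|=\frac{|\xi(u)|}{|\xi|}\,|w_0|\gtrsim\delta'(a)\,r'(a').$$
Since $u\in CI(z(a'))$, (1.1) gives (3.1).

*Step 2: gaps.* Call a final part *long* if its length is at least $L_1=C_1m$, where $C_1$ is a large constant. Removing the long final parts from $[0,\Theta]$ leaves $O(m)$ intervals, which we call *gaps*. A gap $[\tau_1,\tau_2]$ consists of $O(m)$ bad blocks, initial parts, and final parts of length less than $L_1$. By (3.1),
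$$\delta'(\tau_2)\ge e^{-Cm^2}\delta'(\tau_1).\tag{3.2}$$
We claim that $\tau_2-\tau_1\lesssim m^2$. If $\tau_1=0$ this follows from (3.2), because $\tau_2/2\le k(0,z(\tau_2))\lesssim\log(1/\delta'(\tau_2))$.

Otherwise $\tau_1$ is the end of a long final part. Put $\tau_0=\tau_1-L_1$ and $t=\delta'(\tau_0)\le e^{CL_1}\delta'(\tau_1)$. By Proposition 2.5(i), Lemma 1.4(iii) applies to $z(\tau_0)$ and $z(\tau_1)$, with $u$ a longest vector of $I(z(\tau_1))$. Together with Lemma 1.5(i) and (1.3), it gives
$$k(0,(1-t)z(\tau_1))\le k(0,z(\tau_0))+C\le k(0,z(\tau_1))-\tfrac12L_1+Cm.\tag{3.3}$$

We now transport this gain down the gap. Let $S=\{0<|\zeta|<1,\ |\arg\zeta|<\theta_0\}$. If $\theta_0$ is small, then $(1-\zeta)w\in D$ for all $\zeta\in S$ and $w\in D$, because $(1-\zeta)w$ is a convex combination of $w$ and $(1-\zeta/|\zeta|)w$. So $(\zeta,y)\mapsto(1-\zeta)F(y)$ maps $S\times U$ holomorphically into $D$, and the Kobayashi distance of $S\times U$ is the maximum of $k_S$ and $k_U$.

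Put $t'=te^{-c(\tau_2-\tau_1)}$, with $c$ so small that $k_S(t,t')\le\frac12(\tau_2-\tau_1)\le k_U(x(\tau_1),x(\tau_2))$. Then, by (3.3) and Lemma 1.5(i),
$$\begin{aligned}k(0,(1-t')z(\tau_2))&\le k(0,(1-t)z(\tau_1))+k_U(x(\tau_1),x(\tau_2))\\&\le k(0,z(\tau_2))-\tfrac12L_1+Cm .\end{aligned}$$
For $C_1$ large it follows that $k(z(\tau_2),(1-t')z(\tau_2))\ge1$. By Lemma 1.4(i),
$$\delta'(\tau_2)\lesssim t'\le e^{Cm-c(\tau_2-\tau_1)}\delta'(\tau_1).$$
Comparison with (3.2) proves the claim.

Thus $\log r'$ decreases by $O(m^2)$ on each gap and by $O(1)$ on each long final part. There are $O(m)$ of each, and we are done. □

**Theorem 3.2:** *For every radius, the curve $F(x(\tau))$, $\tau\ge\tau_0$, has Euclidean length at most $C\exp(-c\,m(x(\tau_0))^{1/3})$. In particular $F$ has a radial limit $F^*(p)$ at every $p\in\partial\Omega$.*

*Proof:* By Lemma 1.2(i), $m(x(\tau'))\ge m(x(\tau))-C$ for $\tau'\ge\tau$. Cut $[\tau_0,\infty)$ at the first times when $m$ reaches the values $\mu=2^im(x(\tau_0))$. Let $[\tau_1,\Theta]$ be a compact part of one of the resulting intervals, so that $\mu-C\le m\le2\mu$ on it. Sum (2.3) for the Euclidean norm, with $\lambda=0$. By (2.2) and Theorem 3.1, the length of this part of the curve is at most
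$$C\Bigl(1+\sum\eta_j\Bigr)\max M_j\lesssim\mu\exp(-c\mu^{1/3}).$$
It remains to sum over $i$. □

**Corollary 3.3:** *If $p\in\partial\Omega$ is not flat, then $F(x)\to F^*(p)$ as $x\to p$.*

*Proof:* For fixed $t\in(0,1)$, Theorem 3.2 gives
$$\limsup_{x\to p}|F(x)-F((1-t)p)|\le C\exp\bigl(-c\,m((1-t)p)^{1/3}\bigr).$$
Since $p$ is not flat, $m((1-t)p)\to\infty$ as $t\to0$. □

## 4. Flat points

Near a flat point the bound of Theorem 3.2 is not small, and we need a further cancellation. First notice that if $m(x(\Theta))\le m_0$, then $[0,\Theta]$ consists of boundedly many windows and bad blocks. So Proposition 2.5(i) gives
$$z(\tau')-z(\tau)\in CI(z(\tau)),\qquad I(z(\tau'))\subseteq CI(z(\tau))\qquad(\tau\le\tau'\le\Theta).\tag{4.1}$$
In this section the constants may depend on $m_0$.

**Lemma 4.1:** *If $q\in\partial D$ is flat, then $p=G^*(q)$ is flat and $F^*(p)=q$.*

*Proof:* Put $y_t=G((1-t)q)$, so that $y_t\to p$ as $t\to0$. By Theorem 3.1, $m(y_t)$ is bounded, so $p$ is flat. By (4.1) applied to $G$, we have $p-y_t\in CI(y_t)$. Lemma 1.7(ii) then gives $F^*(p)=\lim F(y_t)=q$. □

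**Theorem 4.2:** *If $p\in\partial\Omega$ is flat, then $F(x)\to F^*(p)$ as $x\to p$.*

*Proof:* Let $x_\nu\to p$. We shall pass to subsequences without mention.

*Step 1: reductions.* Take $m_0$ larger than the supremum of $m$ on the radius ending at $p$. Replace $x_\nu$ by the first point of the segment $[0,x_\nu]$ where $m=m_0$, if there is one. The new sequence still tends to $p$. By Theorem 3.2, $F(x_\nu)$ changes by an amount that is small when $m_0$ is large.

So we can assume that $m(x_\nu)\le m_0$ and $F(x_\nu)\to q$, and we must prove that $q=F^*(p)$. By Theorem 3.1, $q$ is flat. Let $\sigma$ and $\sigma'$ define the complex supporting lines at $p$ and $q$, and put
$$b=|\sigma(x_\nu)|,\qquad b'=|\sigma'(F(x_\nu))|.$$
Let $x(\tau)$ be the radius through $x_\nu=x(\Theta)$. We use the notation of Section 2, omitting the index $\nu$, and write $\delta(\tau)=\delta_\Omega(x(\tau))$ and $\delta'(\tau)=\delta_D(z(\tau))$.

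Let $h'$ be a unit vector along a longest vector of $I(z(\Theta))$. By (4.1), $h'\in CI(z(\tau))$ for all $\tau\le\Theta$. So Lemma 1.4(iii) yields
$$k\bigl(z(\tau),(1-\delta'(\tau))z(\tau')\bigr)\le C\qquad(\tau\le\tau'\le\Theta).\tag{4.2}$$
With (1.3) and Lemma 1.4(i), this implies $\delta'(\tau')\lesssim e^{-c(\tau'-\tau)}\delta'(\tau)$.

*Step 2: the upper part of the radius.* Let $\tau_*$ be the last time in $[0,\Theta]$ at which $\delta(\tau)\ge b$ or $\delta'(\tau)\ge b'$. Then $\tau_*\to\infty$, and if $\tau_*<\Theta$ we have
$$\delta(\tau)/b+\delta'(\tau)/b'\lesssim e^{-c(\tau-\tau_*)}\qquad(\tau_*\le\tau\le\Theta).\tag{4.3}$$
Fix $\Lambda\ge0$ and put $\tau=\min\{\tau_*+\Lambda,\Theta\}$. We claim that $z(\tau)\to F^*(p)$.

We have $x(\tau)\to p$, and either $\delta(\tau)\gtrsim b$ or $\delta'(\tau)\gtrsim b'$, with constants depending on $\Lambda$. In the first case $|\sigma(x(\tau))|\lesssim b+e^{-\tau}\lesssim\delta(\tau)$, and Lemma 1.7(ii) applies.

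In the second case let $z(\tau)\to\tilde q$. The point $\tilde q$ is flat. By (4.1) it is the center of a disk in $\overline D$ parallel to $q-\tilde q$, so its complex supporting line is $\{\sigma'=0\}$. Again by (4.1),
$$|\sigma'(z(\tau))|\le b'+C\max_{I(z(\tau))}|d\sigma'|\lesssim\max_{I(z(\tau))}|d\sigma'|.$$
Lemma 1.7(ii) applied to $G$ gives $G^*(\tilde q)=p$, and Lemma 4.1 gives $\tilde q=F^*(p)$.

By a diagonal argument, the claim remains true for some $\Lambda=\Lambda_\nu\to\infty$. So it suffices to prove that the length of $z(\cdot)$ on $[\tau_*+\Lambda_\nu,\Theta]$ tends to zero.

*Step 3: rescaling.* Let $\sigma(x_\nu)/b\to\omega\in\overline\Sigma$. Since $\omega\ne0$, the sector $\Sigma$ contains an open half-disk centered at $\omega$. Let $n$ be the complex multiple of $x_\nu$ such that $d\sigma(n)$ is the unit vector along the axis of this half-disk. By Lemma 1.7(i), there are $c>0$ and $\theta_\nu\to\pi/2$ such that
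$$x_\nu+cb\,e^{i\theta}n\in\Omega,\qquad F(x_\nu)+cb'e^{i\theta}n'\in D\qquad\text{for }|\theta|\le\theta_\nu,\tag{4.4}$$
where $n'$ is chosen in the same way for $D$. The vectors $h$ and $h'$ become parallel to the supporting lines. So $(n,h)$ and $(n',h')$ are uniformly non-degenerate bases.

Take any times $\tau=\tau_\nu\in[\tau_*+\Lambda_\nu,\Theta]$, and introduce the affine coordinates
$$y\mapsto x(\tau)+y_1\delta(\tau)n+y_2h,\qquad w\mapsto z(\tau)+w_1\delta'(\tau)n'+w_2h'.$$
By (1.2), in these coordinates both indicatrices at the origin are comparable to the unit ball. By Theorem 1.3, $F=(F_1,F_2)$ converges to a biholomorphism $F_\infty\colon\Omega_\infty\to D_\infty$. The functions $y_2$ and $w_2$ are bounded on the limit domains.

The points $x_\nu$ and $F(x_\nu)$ have bounded coordinates, the latter by (4.1). So (4.3) and (4.4) show that both limit domains are mapped into themselves by the translations
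$$y\mapsto y+s:=(y_1+s,y_2),\qquad\operatorname{Re}s\ge0.$$
In particular their slices $\{y_2=\text{const}\}$ and $\{w_2=\text{const}\}$ are half-planes. The point $x(\tau-\log(1+t))$ has coordinates $(t\gamma,0)$, where $\gamma$ converges. Since $\delta(\tau')\approx e^{-\tau'}$, the limit ray enters its half-plane non-tangentially.

Let $Z$ be the pull-back by $F$ of the vector field $\partial/\partial w_1$, and $Z_\infty$ its limit. Then $iZ_\infty$ is complete on $\Omega_\infty$.

*Step 4: $Z_\infty=a\,\partial/\partial y_1$ for a real constant $a\ne0$.* The function
$$u(y)=1/\kappa(y;Z_\infty(y))=1/\kappa(F_\infty(y);\partial/\partial w_1)$$
is a concave function of $F_\infty(y)$, hence plurisuperharmonic. Moreover $\log u$ is Lipschitz for the Kobayashi distance. We first show that
$$u(y+s)\ge c_y(1+\operatorname{Re}s),\tag{4.5}$$
locally uniformly in $y$.

Fix $t\ge1$, and put $\tau'=\tau-\log(1+t)$ and $R=\lim\delta'(\tau')/\delta'(\tau)$. Then $u(t\gamma,0)\gtrsim R$. The point $(1-\delta'(\tau'))z(\tau)$ converges to a point of the half-plane $\{w_2=0\}\cap D_\infty$, of modulus $\lesssim R$ and at distance $\gtrsim1+R$ from its boundary. Its Kobayashi distance from the origin is thus at most $\frac12\log(1+R)+C$. By (1.3) and (4.2),
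$$\tfrac12\log(1+t)\le\tfrac12\log(1+R)+C.$$
So for all large $t$ we have $u(\cdot,0)\gtrsim t$ at $t\gamma$, and hence on a disk of radius $ct$ around it. Compare $u(\cdot,0)$ with the harmonic measure of this disk in the half-plane, and let $t\to\infty$. We obtain (4.5) for $y=0$. The general case follows from $k(y+s,0+s)\le k(y,0)$.

Now let $(\varphi,\rho)$ be any geodesic pair of $\Omega_\infty$. For $\operatorname{Re}s\ge0$ put
$$W_s(\lambda)=d\rho_{\varphi(\lambda)}\bigl(Z_\infty(\varphi(\lambda)+s)\bigr),\qquad A_\lambda(s)=(1-|\lambda|^2)W_s'(\lambda)+2\bar\lambda W_s(\lambda).$$
Imaginary translations are automorphisms, and $k(y,y+\operatorname{Re}s)\le\frac12\log(1+\operatorname{Re}s)+C_y$. So Lemma 1.2(iii) gives $\kappa(y;\cdot)\le C_y(1+\operatorname{Re}s)\,\kappa(y+s;\cdot)$. By (4.5), $W_s(\lambda)$ is bounded in $s$, locally uniformly in $\lambda$. Hence $A_\lambda$ is a bounded holomorphic function of $s$.

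If $s$ is imaginary, the field $iZ_\infty(\cdot+s)$ is complete. Let $\Phi_t$, $t\in\mathbb R$, be its flow. The self-maps $\rho\circ\Phi_t\circ\varphi$ of $\Delta$ reduce to the identity at $t=0$. Differentiating the Schwarz-Pick inequality at $t=0$ shows that $A_\lambda(s)$ is real. By reflection and Liouville's theorem, $A_\lambda$ is constant.

Thus $E=W_s-W_0$ satisfies $(1-|\lambda|^2)E'+2\bar\lambda E=0$, which forces $E=0$. Since $\varphi$ can pass through any point in any direction, $Z_\infty(y+s)=Z_\infty(y)$. As $y_2$ is bounded, the second component of $Z_\infty$ is $O(1/u)$, and letting $s\to+\infty$ in (4.5) shows that it vanishes. So $Z_\infty=a(y_2)\,\partial/\partial y_1$. Completeness of $iZ_\infty$ on half-planes makes $a(y_2)$ real, hence constant.

In particular,
$$\partial F_2/\partial y_1\to0,\qquad\text{and }\det dF_\infty\text{ does not depend on }y_1.\tag{4.6}$$

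*Step 5: linearization.* Replace $\eta_j$ by $1$ for the block containing $\tau_*$. Choose $\vartheta\in(1/2,1)$ with $\vartheta>e^{-cL}$, where $c$ is the constant in (4.3), and put
$$\hat\eta_j=\sum_i\vartheta^{|i-j|}\eta_i .$$
By (2.2), $\sum_j\hat\eta_j\lesssim1$. It therefore suffices to prove that $|\dot z(\tau)|=o(\hat\eta_j)$, uniformly for $\tau\in J_j\cap[\tau_*+\Lambda_\nu,\Theta]$.

Assume by contradiction that $|\dot z(\tau)|\gtrsim\varepsilon:=\hat\eta_j$ for some times $\tau=\tau_\nu\in J_j$ in this range, and rescale as in Step 3. By (4.3) and the choice of $\vartheta$,
$$\delta(\tau)/b+\delta'(\tau)/b'=o(\varepsilon).\tag{4.7}$$
The component of $\dot z(\tau)$ along $n'$ is $O(\delta'(\tau))=o(\varepsilon)$. Therefore
$$\Bigl|\frac{\partial F_2}{\partial y_1}(0)\Bigr|\gtrsim\varepsilon,\tag{4.8}$$
and (4.6) forces $\varepsilon\to0$. In particular $J_j$ is good, and $\eta_j\le\varepsilon$.

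For the Euclidean norm and $|\lambda|\le c$, (2.3) gives $V_i\lesssim\hat\eta_i\le2^{|i-j|}\varepsilon$. By Proposition 2.2(iii) this bound persists under small complex displacements along the radius. In the coordinates $y$, and for each fixed $t\ge0$, it gives
$$|\partial F_2/\partial y_1|\lesssim\varepsilon\,(1+t)^{-1}\,2^{\log(1+t)/L}\lesssim\varepsilon\,(1+t)^{-1/2}$$
on a neighborhood of $(t\gamma,0)$ of size independent of $\nu$. So $\varepsilon^{-1}\partial F_2/\partial y_1$ converges, near the ray, to a holomorphic function $H$ that tends to zero at infinity along the ray. By (4.8), $H(0)\ne0$. We shall reach a contradiction by proving that $\partial H/\partial y_1=0$ near the origin.

The second component of $Z$ is $-(\partial F_2/\partial y_1)/\det dF$. Hence, in the $C^1$ sense near the origin,
$$Z=\bigl(a+o(1),\ \varepsilon Y+o(\varepsilon)\bigr),\qquad Y=-H/\det dF_\infty.\tag{4.9}$$

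Put $K(y,v)=\log\kappa(y;v)$, for the $\nu$-th rescaled domain. By Proposition 2.2(ii), for $y$ and $v_1/v_2$ small,
$$K(y,v)=g(y_2)+\log|v_2|+O(\varepsilon),$$
where $g$ converges in $C^2$ to a function $g_\infty$. Recall that $1/\kappa$ is concave in $y$ and that $\kappa$ is convex in $v$. So $K$ is differentiable almost everywhere, and we can bound its derivatives by difference quotients. Those in $y_1$ and $v_1$ are $O(\varepsilon)$. Those in $y_2$ and $v_2$ converge to the derivatives of $g_\infty(y_2)+\log|v_2|$.

Fix $y$ and $v=(s,1)$, with $y$ and $s$ small, at which all the functions $K$ are differentiable. For a holomorphic vector field $X$ put
$$\mathcal L(X)=2\,\partial_yK\cdot X(y)+2\,\partial_vK\cdot dX_y(v).$$
This is complex linear in $X$. Its real part is the derivative of $\log\kappa$ along the flow of $X$, so it is non-positive when the forward flow consists of self-maps. Writing $\partial_1=\partial/\partial y_1$ and $\partial_2=\partial/\partial y_2$, we have $\mathcal L(\partial_1)=O(\varepsilon)$ and, by (4.9),
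$$\mathcal L(Z)=a\,\mathcal L(\partial_1)+\varepsilon\bigl(2Y\partial_2g_\infty+\partial_2Y+s\,\partial_1Y\bigr)+o(\varepsilon).\tag{4.10}$$

Now consider the homotheties of $\Omega$ and of $D$ toward the points in (4.4), with $\theta=\pm\theta_\nu$. Up to positive factors, their generators on the rescaled $\Omega$ are
$$e^{\pm i\theta_\nu}\partial_1+O(\delta(\tau)/b)\qquad\text{and}\qquad e^{\pm i\theta_\nu}Z+O(\delta'(\tau)/b').$$
By (4.7), the real parts of $e^{\pm i\theta_\nu}\mathcal L(\partial_1)$ and $e^{\pm i\theta_\nu}\mathcal L(Z)$ are at most $o(\varepsilon)$. Both $\mathcal L(\partial_1)$ and $\mathcal L(Z)$ are $O(\varepsilon)$, and $\theta_\nu\to\pi/2$. So both have imaginary part $o(\varepsilon)$. Since $a$ is real, (4.10) gives
$$\operatorname{Im}\bigl(2Y\partial_2g_\infty+\partial_2Y+s\,\partial_1Y\bigr)=0 .$$
This holds for almost all small $y$ and $s\in\mathbb C$, hence for all of them. Therefore $\partial_1Y=0$, and by (4.6) also $\partial_1H=0$. So $H$ is constant along the ray, which is the desired contradiction. □

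*Proof of Theorem 0.2:* By Corollary 3.3 and Theorem 4.2, $F$ has a limit at every boundary point, and so it extends continuously to $\overline\Omega$. The same holds for $G$. By density the two extensions are inverse to each other. □

## 5. Dynamics

We can now say that, in dimension two, the boundary behavior of iterates does not depend on the convex realization of the domain.

**Corollary 5.1:** *Let $F\colon\Omega\to D$ be a biholomorphism between bounded convex domains in $\mathbb C^2$, and let $\overline F$ be its extension. Then:*

(i) *$T(F\circ f\circ F^{-1})=\overline F(T(f))$ for every $k_\Omega$-nonexpansive (e.g., holomorphic) self-map $f$ of $\Omega$;*

(ii) *the Wolff-Denjoy theorem holds in $\Omega$ if and only if it holds in $D$;*

(iii) *$\overline F$ maps the flat points of $\partial\Omega$ onto the flat points of $\partial D$.*

*Proof:* Since $\overline F$ and its inverse are uniformly continuous, a subsequence of iterates of $f$ converges to a map $\phi$ if and only if the corresponding iterates of $F\circ f\circ F^{-1}$ converge to $\overline F\circ\phi\circ F^{-1}$. This gives (i) and (ii). Assertion (iii) follows from Lemma 4.1, applied to $F$ and to $G$. □

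For instance, the Wolff-Denjoy theorem of [Bu] and [AR] holds in every bounded convex domain of $\mathbb C^2$ that is merely biholomorphic to a strictly convex one.

**Remark 5.2:** The restriction on the dimension is not due to the method. On $\{\operatorname{Re}z_1>0,\ \operatorname{Im}z_1>0\}\times\mathbb C$ put
$$\psi=|z_2|^3\Bigl(\frac1{\operatorname{Re}z_1}+\frac1{\operatorname{Im}z_1}\Bigr)+\operatorname{Re}z_1+\operatorname{Im}z_1,\qquad g=\frac{z_2^3}{15z_1}.$$
Let $A=|v_2/z_2|$ and $B=|v_1/z_1|$. The second derivative of $\psi$ in the direction $v$ is at least $|g|(10A^2+5B^2)$, while that of $g$ has modulus at most $|g|(9A^2+5B^2)$. Hence $\{|z_3|+\psi<1\}$ and $\{|z_3-g|+\psi<1\}$ are bounded convex domains in $\mathbb C^3$. The shear $(z_1,z_2,z_3+g)$ maps the first onto the second. Its limit along $(t+it,\lambda t^{1/3},0)$, as $t\to0^+$, depends on $\lambda$, for $|\lambda|<1/2$.
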